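\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\al{\alpha}
\newcommand\om{\omega}
\newcommand\ep{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cS{\mathcal S}
\newcommand\cU{\mathcal U}
\newcommand\cZ{\mathcal Z}
\newcommand\oB{\overline{B}}
\newcommand\BG{B\Gamma^{\mathrm{sp}}_{2n}}
\newcommand\oBG{\overline{B}\Gamma^{\mathrm{sp}}_{2n}}
\newcommand\sy{\mathrm{s}}
\newcommand\hq{/\!\!/}
\DeclareMathOperator\Diff{Diff}
\DeclareMathOperator\Ham{Ham}
\DeclareMathOperator\Symp{Symp}
\DeclareMathOperator\Sp{Sp}
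\DeclareMathOperator\Sing{Sing}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\cs{cs}
\DeclareMathOperator*\hocolim{hocolim}

\begin{document}

\title{The Mather--Thurston theorem for\\ quantomorphisms and symplectomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Mather--Thurston theorem for symplectic manifolds of every dimension.
It identifies the local homology of the groups of quantomorphisms, Hamiltonian
diffeomorphisms and symplectomorphisms with the homology of spaces of transversely
symplectic Haefliger structures. For a compact manifold, the local homology therefore
depends only on the homotopy type, the symplectic tangent bundle, and the class of
the symplectic form. In degree two, this describes the central extensions of the
Hamiltonian group without any continuity assumption, in terms of the Roger cocycles
and of one abelian group that depends only on the dimension.
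\end{abstract}

\section{Introduction}

The passage from Lie algebra cocycles to group cocycles goes through the space
$\oB G$ that classifies flat connections on trivial $G$-bundles. Here $G$ is a Lie
group, possibly of infinite dimension. If $G^\delta$ denotes the underlying discrete
group, then there is a fibration
\begin{equation}\label{fibration}
\oB G\longrightarrow BG^\delta\longrightarrow BG\,.
\end{equation}
The homology of $\oB G$ is called the \emph{local homology} of $G$. Continuous Lie
algebra cocycles can be integrated over its cycles, and together with the topology of
$G$, it governs the homology of $G^\delta$. In degree two it controls the central
extensions of $G$, and in higher degrees the characteristic classes of flat bundles.

We study local homology for three groups attached to a compact, connected
symplectic manifold $(M,\om)$ of dimension $2n$: the symplectomorphism group
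$\Symp(M,\om)$, the Hamiltonian group $\Ham(M,\om)$, and, if there is a prequantum
bundle $(P,\theta)$, the quantomorphism group $\Diff(P,\theta)$. The Lie algebra of
the last group is the Poisson algebra $C^\infty(M)$. Janssens and Vizman \cite{JV16}
proved that its continuous central extensions are classified by $H^1(M,\R)$, through
the cocycles of Roger \cite{Ro95}. In \cite{JV}, they integrated a lattice of these
cocycles to extensions of $\Diff(P,\theta)_0$ and of the universal cover
$\widetilde{\Ham}(M,\om)$. Their classification involves nothing but the algebraic
topology of $M$. We ask whether this remains so for the groups themselves, without
continuity assumptions and in all degrees.

For the group of all diffeomorphisms, the answer is the theorem of Mather and
Thurston \cite{Ma73,Th74,Ma76}: the local homology is that of a space of sections
over $M$, whose fiber is Haefliger's classifying space for foliations with framed
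normal bundle. McDuff \cite{McD82} proved the analogue for volume preserving
diffeomorphisms, which covers symplectic surfaces, and Nariman \cite{Na23} treated
contactomorphisms and PL homeomorphisms. For symplectic manifolds of dimension
$2n\geq4$, the first local homology group was computed by Banyaga \cite{Ba78}, but we
know of no earlier version of the Mather--Thurston theorem.

In this paper we prove that theorem. Let $\Gamma^{\mathrm{sp}}_{2n}$ be the groupoid
of germs of symplectomorphisms of $\R^{2n}$. Its classifying space carries a normal
bundle $\nu$ and a transverse symplectic class $u\in H^2(\BG,\R)$. Consider the space
$\cS^\sy(M)_0$ of those lifts
\begin{equation}\label{lifts}
\vcenter{\xymatrix{
 & \BG\ar[d]^{\nu}\\
M\ar[r]_-{TM}\ar@{-->}[ur] & B\Sp(2n,\R)
}}
\end{equation}
that pull $u$ back to $[\om]$. We show that the natural map from $\oB\Symp(M,\om)$ to
this space induces an isomorphism
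\[
H_*\big(\oB\Symp(M,\om),\mathbb Z\big)\;\simeq\;H_*\big(\cS^\sy(M)_0,\mathbb Z\big)
\]
in all degrees. This is Theorem~\ref{sympthm}, which also holds for noncompact
manifolds, with compact supports. We derive it from the corresponding result for the
Poisson algebra and the quantomorphism group, Theorem~\ref{mainthm}.

Thus local homology is blind to symplectic rigidity. It is determined by the homotopy
type of $M$, the symplectic vector bundle $TM$, and the class $[\om]$. For the
homotopy fiber $\oBG$ of $\nu$, we find that $\pi_{2n+1}(\oBG)\simeq\R$ for every $n$.
For central extensions, we obtain an exact sequence
\[
H^{2n-2}(M,\R)\to\pi_{2n+2}(\oBG)\to H_2\big(\oB\Ham(M,\om)\big)\to H^{2n-1}(M,\R)\to0\,,
\]
in which the map onto $H^{2n-1}(M,\R)$ is integration of the Roger cocycles. We do not
compute the universal group $\pi_{2n+2}(\oBG)$.

The classical proofs rely on the fact that a large ball can be isotoped into a small
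one, which fails for symplectic balls. Our replacement is Proposition~\ref{size}: the
local homology of a box in $\R^{2n}$ does not change when the box is made longer. The
proof uses only fragmentation and short translations. The other tools are adapted from
earlier work. We use Thurston's fragmentation map, corrected here by a Moser flow, the
group completion argument of Segal and McDuff \cite{MS76,Se78,McD80}, and nonabelian
Poincar\'e duality. It is important to work with Hamiltonian functions instead of
symplectic vector fields, because functions can be cut off.

\section{Flat connections and Haefliger structures}

From now on, $(M,\om)$ is a symplectic manifold of dimension $2n\geq2$, without
boundary and not necessarily compact. Our conventions are $i_{X_f}\om=-df$ and
$\{f,g\}=X_fg$. Homology has integral coefficients unless stated otherwise. We do not
distinguish a simplicial set from its realization, and we write $\Sing$ for the
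simplicial set of smooth singular simplices.

\subsection{Flat connections}

Let $\Delta$ be a simplex or a product of simplices, with coordinates $t_i$. A vector
on $\Delta\times M$ is \emph{vertical} if it is tangent to a fiber $\{t\}\times M$.
The pullback of $\om$ to $\Delta\times M$ is again denoted by $\om$.

\begin{Definition}
On an open subset of $\Delta\times M$, a \emph{flat symplectic connection} is a closed
2-form $\eta$ that restricts to zero on the fibers and satisfies $(\om+\eta)^{n+1}=0$.
A \emph{flat Hamiltonian connection} is a 1-form $\al$ that restricts to zero on the
fibers and satisfies $(\om+d\al)^{n+1}=0$.
\end{Definition}

The kernel of $\om+\eta$ is a foliation complementary to the fibers, with symplectic
holonomy, and every such foliation comes from a unique $\eta$. If
$\al=-\sum H_i\,dt_i$, then the vectors $\partial_i+X_{H_i}$ are orthogonal to the
fibers for $\om+d\al$, and flatness is the Maurer--Cartan equation
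\begin{equation}\label{MC}
\partial_iH_j-\partial_jH_i+\{H_i,H_j\}=0\,.
\end{equation}

Let $\cB^\sy(M)$ and $\cB(M)$ be the simplicial sets whose $k$-simplices are the
compactly supported flat symplectic, respectively Hamiltonian, connections on
$\Delta^k\times M$. Holonomy identifies $\cB^\sy(M)$ with $\Sing(G)/G$ for
$G=\Symp_c(M,\om)$, and this quotient is the usual model for $\oB G$. Thus
\[
\cB^\sy(M)=\oB\Symp_c(M,\om)\,.
\]
In the same way, $\cB(M)=\oB\Diff(P,\theta)$ if $M$ is compact and prequantizable, and
$\cB(\R^{2n})=\oB\Ham_c(\R^{2n})$.

More generally, let $Z\subseteq M$ be locally closed. The \emph{support} of a germ of
a form along $\Delta\times Z$ is the set of $z\in Z$ for which the germ along
$\Delta\times\{z\}$ is nonzero. The $k$-simplices of $\cB(Z)$ are the germs along
$\Delta^k\times Z$ of flat Hamiltonian connections with compact support. There is only
one vertex, so $\cB(Z)$ is pointed and connected.

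In each degree, $\cB(Z)$ is the set of compactly supported sections over $Z$ of a
sheaf of pointed sets on $M$. This has the following consequences. If $U$ is open in
$Z$, then extension by zero identifies $\cB(U)$ with the subcomplex of $\cB(Z)$ of
simplices with support in $U$. If $U$ and $V$ are disjoint and open in $Z$, then
\begin{equation}\label{product}
\cB(U\cup V)=\cB(U)\times\cB(V)\,.
\end{equation}
If $C$ is closed in $Z$, then there is a restriction map $\cB(Z)\to\cB(C)$. For a
decreasing sequence of closed subsets $C_i$, the colimit of the $\cB(C_i)$ is
$\cB(\bigcap C_i)$.

\subsection{Symplectic Haefliger structures}

For a smooth simplex $c\colon\Delta^k\to M$, let $\hat c(t)=(t,c(t))$ be its graph.
Let $E^\sy$ be the simplicial set of pairs $(c,\eta)$, where $\eta$ is a germ of a flat
symplectic connection along the graph of $c$. Define $E$ in the same way, with
Hamiltonian connections. Both map to $\Sing M$, and both have a zero section. We write
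$F^\sy$ and $F=\cB(\{0\})$ for their fibers over the origin of $\R^{2n}$.

Let $\cA^p$ and $\cZ^p$ be the simplicial vector spaces of all $p$-forms and of closed
$p$-forms on simplices. Then $\cA^p$ is contractible, $\cZ^p$ is an Eilenberg--MacLane
space $K(\R,p)$ for the discrete group $\R$, and $d\colon\cA^1\to\cZ^2$ is a Kan
fibration. Define $e\colon E^\sy\to\cZ^2$ by $e(c,\eta)=\hat c^*\eta$.

\begin{Lemma}\label{bundles}
The map $(c,\al)\mapsto((c,d\al),\hat c^*\al)$ is an isomorphism
\begin{equation}\label{pullback}
E\simeq E^\sy\times_{\cZ^2}\cA^1\,.
\end{equation}
Moreover, $E$ and $E^\sy$ are fiber bundles over $\Sing M$, with fibers $F$ and $F^\sy$.
\end{Lemma}

\begin{proof}
Let $\eta$ be a germ along the graph of $c$ of a closed 2-form that is zero on the
fibers, and let $\hat c^*\eta=d\gamma$. Contract a neighborhood of the graph onto the
graph along the fibers, and let $\kappa$ be the associated homotopy operator. Then
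$\al=\kappa\eta+\gamma$ is zero on the fibers, $d\al=\eta$, and $\hat c^*\al=\gamma$.
These properties determine $\al$, since a germ of a closed 1-form that is zero on the
fibers is pulled back from $\Delta^k$. This proves \eqref{pullback}.

Given $c$, choose a smooth family of germs of Darboux charts
$\varphi_t\colon(\R^{2n},0)\to(M,c(t))$, and put $\Phi(t,x)=(t,\varphi_t(x))$. By the
first paragraph, $\Phi^*\om=\om_{\mathrm{std}}+d\al_0$ with $\al_0$ zero on the fibers.
The maps $\al\mapsto\al_0+\Phi^*\al$ and $\eta\mapsto d\al_0+\Phi^*\eta$, together with
their pullbacks along all simplicial operators, trivialize $E$ and $E^\sy$ over $c$.
\end{proof}

In particular, the realizations of $E$ and $E^\sy$ are Serre fibrations
\cite[Ch.~III]{GZ67}.

\begin{Remark}[\bf Relation to Haefliger's space]\label{haefliger}
The bundle $E^\sy$ is the standard foliated microbundle model for the pullback of
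$\nu\colon\BG\to B\Sp(2n,\R)$ along $TM$, cf.\ \cite{Ha71,Ma76}. Indeed, the foliation
defined by $\eta$ induces a $\Gamma^{\mathrm{sp}}_{2n}$-structure on the graph of $c$,
with normal bundle $c^*TM$. Conversely, such a structure is a germ of a transversely
symplectic foliation on a microbundle, complementary to its fibers. An isomorphism of
the normal bundle with $c^*TM$ extends to a fiberwise symplectic identification of this
microbundle with a neighborhood of the graph. The space of extensions is contractible,
since the germs of symplectomorphisms tangent to the identity are contracted by
$g\mapsto\lambda^{-1}g(\lambda\,\cdot\,)$.

Thus $F^\sy\simeq\oBG$. The transverse symplectic form is $\om+\eta$, so $e$ represents
$u-[\om]$. By \eqref{pullback}, the bundle $E$ is the homotopy pullback of
\begin{equation}\label{universal}
(\nu,u)\colon\BG\to B\Sp(2n,\R)\times K(\R,2)
\end{equation}
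along $(TM,[\om])$.
\end{Remark}

\subsection{The scanning map}

A \emph{box} in $\R^{2n}$ is a product of $2n$ nonempty bounded intervals, each of
which may be open, half-open, closed, or a point. Let $Z$ be an open subset of $M$, or
a box in $M=\R^{2n}$. For compact $K\subseteq Z$, let $\cS(Z,K)$ be the space of
sections of the realization of $E$ over $\Sing Z$ that are zero over
$\Sing(Z\setminus K)$. We regard it as a simplicial set, and we let $\cS(Z)$ be the
union over all $K$. This is a model for the space of compactly supported sections of
$E$ over $Z$. The space $\cS^\sy(M)$ is defined likewise from $E^\sy$, and
$\cS^\sy(M)_0$ denotes the component of its zero section.

Taking the germ of a connection along a graph is a simplicial map
$\cB(Z)\times\Sing Z\to E$. Its adjoint, and the analogous map for symplectic
connections, are the \emph{scanning maps}
\begin{equation}\label{scan}
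\cB(Z)\to\cS(Z)\,,\qquad\cB^\sy(M)\to\cS^\sy(M)_0\,.
\end{equation}
If $U$ is open in $Z$, then by excision, $\cS(U)$ is weakly equivalent to the union of
the $\cS(Z,K)$ with $K\subseteq U$. We use this model for $\cS(U)$ whenever an ambient
$Z$ is given. Scanning then commutes with extension by zero and with restriction.

\section{Fragmentation}

Thurston fragments a flat connection by reparametrizing the simplex in a way that
depends on the point of $M$, see \cite{Th74,Ma76,Na23}. This operation changes the
symplectic form on the fibers. We first describe a canonical and local way to change
it back. Fix a Riemannian metric on $M$.

\subsection{A Moser normal form}

\begin{Lemma}\label{moser}
Let $W\subseteq M$ be open and relatively compact, $K\subset W$ compact, and $\ep>0$.
Let $\beta$ be a 1-form on $\Delta\times W$ with $(\om+d\beta)^{n+1}=0$, whose
restrictions to the fibers are sufficiently $C^1$-small, in terms of $W$, $K$ and
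$\ep$. Then $\beta$ determines a flat Hamiltonian connection $N(\beta)$ near
$\Delta\times K$, with the following properties.
\begin{itemize}
\item[\rm(a)] $N$ commutes with restriction to the faces of $\Delta$.
\item[\rm(b)] If $V\subseteq W$ is open and $\beta$ is zero on the fibers of
$\Delta\times V$, then $N(\beta)=\beta$ on $\Delta\times V$.
\item[\rm(c)] Let $T\subseteq\Delta$ be open, and let $V$ be the $\ep$-neighborhood in
$W$ of a point $x\in K$. If $\beta|_{T\times V}$ is pulled back from $V$, then
$N(\beta)$ vanishes near $T\times\{x\}$.
\end{itemize}
\end{Lemma}

\begin{proof}
For $r\in[0,1]$, the form $\om_r=\om+r\,d\beta$ is nondegenerate on the fibers. Hence
there is a unique vertical vector field $Y_r$ such that $\beta+i_{Y_r}\om_r$ is zero on
the fibers. It is small, so its flow $\psi_r$ exists near $\Delta\times K$ for
$r\in[0,1]$, and moves points by less than $\ep/2$. Put
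\[
N(\beta)=\int_0^1\psi_r^*\big(\beta+i_{Y_r}\om_r\big)\,dr\,.
\]
This form is zero on the fibers, since $\psi_r$ preserves them. From
$\frac{d}{dr}\psi_r^*\om_r=d\psi_r^*(\beta+i_{Y_r}\om_r)$ we obtain
\[
\om+dN(\beta)=\psi_1^*(\om+d\beta)\,,
\]
so $N(\beta)$ is flat. Property (a) holds because $Y_r$ is determined fiber by fiber,
and in case (b) we have $Y_r=0$ on $\Delta\times V$. In case (c), the trajectories
starting near $T\times\{x\}$ stay in $T\times V$, where nothing depends on $t$. Near
$T\times\{x\}$, the form $N(\beta)$ is therefore pulled back from $M$. As it is zero on
the fibers, it vanishes there.
\end{proof}

\subsection{Weiss covers}

An open cover $\cU$ of $Z$ is a \emph{Weiss cover} if every finite subset of $Z$ lies
in one of its members. For a finite nonempty subset $A\subseteq\cU$, write $U_A$ for
the intersection of its members. All homotopy colimits below are unpointed, and are
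taken over the poset of these subsets.

\begin{Proposition}\label{fragment}
For every Weiss cover $\cU$ of a locally closed set $Z\subseteq M$, the map
$\hocolim_A\cB(U_A)\to\cB(Z)$ is a weak equivalence.
\end{Proposition}

\begin{proof}
The $\cB(U_A)$ are the finite intersections of the subcomplexes $\cB(U)$, $U\in\cU$.
Their homotopy colimit is therefore equivalent to their union $\cB(\cU)$. It suffices to
deform a given map $(L,L_0)\to(\cB(Z),\cB(\cU))$ from a finite simplicial pair into
$\cB(\cU)$, through maps of pairs.

By simplicial approximation, we may assume that $L$ is ordered and that the map is a
compatible family $\al$ of flat connections over the simplices of $L$. Restricting
$\al$ to a barycentric subdivision gives a homotopic map of pairs, as one sees by
pulling $\al$ back to a triangulation of $[0,1]\times L$ that joins $L$ to its
subdivision.

Let $k\geq\max(1,\dim L)$, and let $K\subseteq Z$ be the union of the supports. The
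sets $(U\cap K)^k$ cover the compact space $K^k$. Hence there is an $\ep>0$ such that
every subset of $K$ that is covered by $k$ closed balls of radius $2\ep$ lies in a
member of $\cU$. Choose smooth functions $\rho_1,\dots,\rho_m\geq0$ on $M$, each
supported in a ball of radius $\ep$, with sum $1$ on a relatively compact neighborhood
$W$ of $K$. We take $W$ so small that $\al$ has compatible representatives near
$L\times\overline W$. Choose smooth nondecreasing functions
$\vartheta_1,\dots,\vartheta_m$ from $[0,1]$ onto $[0,1]$ whose derivatives have
disjoint supports, and put
\[
\mu_s(t,x)=(1-s)\,t+s\sum_{j}\vartheta_j(t)\rho_j(x)\,,\qquad s,t\in[0,1],\ x\in W\,.
\]
This is nondecreasing in $t$, and it fixes $t=0$ and $t=1$. On the simplex
$\Delta^q=\{0\leq t_1\leq\dots\leq t_q\leq1\}$, define
\[
\lambda\colon[0,1]\times\Delta^q\times W\to\Delta^q\times W\,,\qquad
\lambda(s,t,x)=\big(\mu_s(t_1,x),\dots,\mu_s(t_q,x),x\big)\,.
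\]
These maps are compatible with the inclusions of faces.

Now subdivide $L$ finely. In the standard coordinates of each new simplex, $\al$
becomes as $C^1$-small as we like. Since the maps $\lambda$ are fixed, so does
$\beta=\lambda^*\al$. As $\lambda^*\om=\om$, we have $(\om+d\beta)^{n+1}=0$. By
Lemma~\ref{moser}, the forms $N(\beta)$ define a flat connection over $[0,1]\times L$
near $K$, equal to $\al$ for $s=0$. If $\al$ vanishes on $\sigma\times V$, for a
simplex $\sigma$ and an open set $V$, then $\beta$ and $N(\beta)$ vanish on
$[0,1]\times\sigma\times V$. Thus $N(\beta)$ extends by zero to a germ along $Z$, and
its support over $[0,1]\times\sigma$ lies in the support of $\al$ over $\sigma$. We
have obtained a homotopy of pairs.

It remains to consider $s=1$. Each point of $\Delta^q$ has a neighborhood $T$ on which
each coordinate $t_i$ ranges over an interval where at most one $\vartheta_j$ is
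nonconstant. Let $C$ be the union of the supports of the corresponding $\rho_j$, of
which there are at most $k$. On $T\times(W\setminus C)$, the map $\lambda(1,t,x)$ is
independent of $t$, so $\beta$ is pulled back from $W\setminus C$. By
Lemma~\ref{moser}(c), the support of $N(\beta)$ over $T$ lies within distance $\ep$ of
$C$, hence in a member of $\cU$. After a further subdivision, the end of the homotopy
therefore lies in $\cB(\cU)$.
\end{proof}

The counterpart for spaces of sections is \emph{nonabelian Poincar\'e duality}. It
identifies compactly supported sections with factorization homology, which satisfies
descent for Weiss covers. We need it in the following form.

\begin{Theorem}\label{NAPD}{\rm\cite[Thm.~5.5.6.6]{Lu17}, \cite{Mat17,AF20}}
Let $E$ be a fibration with a zero section over a $d$-dimensional manifold $Z$ without
boundary, and suppose that its fibers are $(d-1)$-connected. Let $\cS(U)$ be the space
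of compactly supported sections over $U$. Then $\hocolim_A\cS(U_A)\to\cS(Z)$ is a weak
equivalence for every Weiss cover of $Z$.
\end{Theorem}

\section{Local homology of boxes}

In this section $M=\R^{2n}$. We single out one coordinate, and we fix a box $Y$ in the
other $2n-1$ coordinates. For $I\subset\R$ we abbreviate $\cB(Y\times I)$ to $\cB(I)$,
and we write $\cB(a,b)$, $\cB(a,b]$, and so on, when $I$ is an interval.

\subsection{Translations and cuts}

\begin{Lemma}\label{translate}
\begin{itemize}
\item[\rm(a)] Let $I$ and its translate $I+v$ be open subintervals of an open interval
$J$. Then the inclusion $\cB(I)\to\cB(J)$ and the translation
$\cB(I)\simeq\cB(I+v)\to\cB(J)$ induce the same map in homology.
\item[\rm(b)] The spaces $\cB(a,b]$ and $\cB[a,b)$ are weakly contractible.
\end{itemize}
\end{Lemma}

\begin{proof}
(a) Regard $v$ as a constant vector field, and let $\ell$ be the linear function with
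$X_\ell=v$. Fix a finite subcomplex of $\cB(I)$. The translates of its supports by
$sv$, $s\in[0,1]$, sweep out a compact subset of $Y\times J$. Choose a smooth function
$\chi$ on $\R^{2n}$ that is $1$ near this set, and whose support meets $Y\times J$ in a
compact set. To a simplex $\al=-\sum H_i\,dt_i$ of the subcomplex, assign the germ
\begin{equation}\label{slide}
-\chi(x)\ell(x)\,ds-\sum_iH_i(t,x-sv)\,dt_i
\end{equation}
along $[0,1]\times\Delta^k\times(Y\times J)$. It satisfies \eqref{MC}, because
$X_{\chi\ell}=v$ near the swept set, while the functions $H_i(t,x-sv)$ have zero germ
elsewhere. It is compatible with faces and degeneracies. Hence the two maps are
homotopic on every finite subcomplex.

(b) Extend the simplices of a finite subcomplex of $\cB(a,b]$ by zero to
$Y\times(-\infty,b]$, and take $v=b-a$. The swept set meets $Y\times(a,b]$ in a compact
set, so we can choose $\chi$ as before, and \eqref{slide} defines a homotopy in
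$\cB(a,b]$. At $s=1$, all simplices have become zero. The other case is symmetric.
\end{proof}

Let $I$ be any interval, and $J\subseteq I$ a nonempty open subinterval. The sets
$Y\times(I\setminus\{t\})$ with $t\in J$ form a Weiss cover of $Y\times I$. By
Proposition~\ref{fragment},
\begin{equation}\label{cuts}
\hocolim_{T\subset J}\;\cB(I\setminus T)\;\simeq\;\cB(I)\,,
\end{equation}
where $T=\{t_0<\dots<t_p\}$ runs through the finite nonempty subsets of $J$. By
\eqref{product}, each term is a product over the components of $I\setminus T$.

\subsection{Independence of the size}

The next result takes the place of compression.

\begin{Proposition}\label{size}
For nonempty bounded open intervals $I\subseteq J$, the inclusion $\cB(I)\to\cB(J)$ is
a homology isomorphism.
\end{Proposition}

\begin{proof}
We show by induction on $k$ that $H_k(\cB(J),\cB(I))=0$ for all such pairs. For $k=0$
this holds by connectedness. Let $k\geq1$, fix $b<c$, and put
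\[
R(a)=H_k\big(\cB(a,c),\cB(a,b)\big)\qquad\text{for }a<b\,.
\]

\emph{The map $R(a)\to R(a')$ is surjective for $a'<a$.} Consider the square of
inclusions
\[
\xymatrix{
\cB(a,b)\ar[r]\ar[d]&\cB(a,c)\ar[d]\\
\cB(a',b)\ar[r]&\cB(a',c)\,,
}
\]
and resolve its four corners by \eqref{cuts}, with cuts $T\subset(a,b)$. By the
Eilenberg--Zilber theorem, the total cofiber of the square of chain complexes that
belongs to $T=\{t_0<\dots<t_p\}$ is equivalent to
\[
C_*\big(\cB(a',t_0),\cB(a,t_0)\big)\otimes C_*\big(\cB((t_0,t_p)\setminus T)\big)
\otimes C_*\big(\cB(t_p,c),\cB(t_p,b)\big)\,.
\]
By induction, the two outer factors have no homology below degree $k$. The product
therefore has none below degree $2k$. Homotopy colimits commute with total cofibers
and preserve connectivity, so the same is true for the total cofiber of the original
square. Since $k<2k$, its $k$-th homology vanishes, which proves the claim.

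\emph{The map $R(a_1)\to R(a_3)$ is zero, where $a_i=b-i(c-b)$.} Let $\tau$ be the
translation by $b-c$, and let $x\in R(a_1)$. The boundary
$\partial x\in H_{k-1}(\cB(a_1,b))$ maps to zero in $\cB(a_1,c)$. As $\tau$ carries
$(a_1,c)$ onto $(a_2,b)$, the class $\tau_*\partial x$ maps to zero in $\cB(a_2,b)$. By
Lemma~\ref{translate}(a), so does $\partial x$. The image of $x$ in $R(a_2)$ therefore
comes from a class $y\in H_k(\cB(a_2,c))$. Again by Lemma~\ref{translate}(a), the image
of $y$ in $\cB(a_3,c)$ agrees with that of $\tau_*y$, which is a class in $\cB(a_3,b)$.
Hence $x$ maps to zero in $R(a_3)$.

For $a\leq a_3$, the map $R(a_1)\to R(a)$ is thus both surjective and zero, so that
$R(a)=0$. In other words, the relative group $H_k$ vanishes whenever an interval is
extended to the right by at most a third of its length. The same argument applies to
extensions to the left. Every inclusion $I\subseteq J$ is a finite composition of such
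extensions, and the exact sequence of a triple completes the induction.
\end{proof}

\subsection{Delooping}

We recall the gluing theorem for homology fibrations, applied to the simplicial
replacement of a diagram.

\begin{Theorem}\label{gluing}{\rm\cite{MS76}}
Let $r_T\colon P_T\to Q_T$ be a map of diagrams of pointed spaces, indexed by a
connected poset, with every $Q_T$ connected. Suppose that the transition maps induce
homology isomorphisms between the homotopy fibers of the $r_T$. Then each of these
fibers maps by a homology isomorphism to the homotopy fiber of $\hocolim_T r_T$.
\end{Theorem}

\begin{Proposition}\label{deloop}
For $a<b$, the natural map from $\cB(a,b)$ to the homotopy fiber of the restriction
$\cB(a,b]\to\cB(\{b\})$ is a homology isomorphism. Moreover, $\cB(\{b\})$ is simply
connected.
\end{Proposition}

\begin{proof}
Let $c>b$, and resolve the restriction $r\colon\cB(a,c]\to\cB[b,c]$ by \eqref{cuts},
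with cuts $T\subset(b,c)$. With $t_0=\min T$ and $D_T=\cB((t_0,c]\setminus T)$, we
obtain maps
\[
r_T\colon\cB(a,t_0)\times D_T\to\cB[b,t_0)\times D_T
\]
that are the identity on the second factor. Since $\cB[b,t_0)$ is weakly contractible,
the homotopy fiber of $r_T$ projects to $\cB(a,t_0)$ by a weak equivalence. The strict
fiber of $r_T$ over the base point is $\cB(a,b)$ for every $T$. By
Proposition~\ref{size}, it maps to the homotopy fiber by a homology isomorphism. These
maps commute with the transition maps, so Theorem~\ref{gluing} applies. It shows that
$\cB(a,b)$ maps to the homotopy fiber of $r$ by a homology isomorphism.

Now let $c$ decrease to $b$. The colimit of the maps $r$ is $\cB(a,b]\to\cB(\{b\})$.
Homotopy fibers and homology commute with filtered colimits of simplicial sets, and the
first assertion follows. As $\cB(a,b]$ is weakly contractible, the homotopy fiber is
the loop space of $\cB(\{b\})$. It is connected because $\cB(a,b)$ is.
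\end{proof}

\begin{Corollary}\label{local}
The space $F$ is $2n$-connected. For every open box $Z\subset\R^{2n}$, the scanning
map $\cB(Z)\to\cS(Z)\simeq\Omega^{2n}F$ is a homology isomorphism.
\end{Corollary}

\begin{proof}
Write $Z=\prod_j(a_j,b_j)$, and for $0\leq i\leq2n$ put
\[
Z_i=\prod_{j\leq i}(a_j,b_j)\times\prod_{j>i}\{b_j\}\,.
\]
Since a box is contractible, $\cS(Z_i)\simeq\Omega^iF$. We claim that
$\cB(Z_i)\to\cS(Z_i)$ is a homology isomorphism for all $i$, and a weak equivalence for
$i<2n$. For $i=0$, this holds by definition. For $i>0$, consider the diagram
\[
\xymatrix{
\cB(Z_i)\ar[r]\ar[d]&\cB(Z_i\cup Z_{i-1})\ar[r]\ar[d]&\cB(Z_{i-1})\ar[d]\\
\cS(Z_i)\ar[r]&\cS(Z_i\cup Z_{i-1})\ar[r]&\cS(Z_{i-1})\,.
}
\]
The lower row is equivalent to the path fibration of $\Omega^{i-1}F$. The spaces in the
middle are weakly contractible, and the right vertical map is a weak equivalence by
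induction. Hence the homotopy fiber of the upper right map is weakly equivalent to
$\cS(Z_i)$. By Proposition~\ref{deloop}, the left vertical map is a homology
isomorphism.

If $i<2n$, then $Z_i$ has a factor that is a point, so $\cB(Z_i)$ is simply connected by
Proposition~\ref{deloop}. The loop space $\cS(Z_i)$ is then connected with $H_1=0$,
hence simply connected as well. Whitehead's theorem gives the claim. Finally, we have
seen that $\Omega^iF$ is simply connected for $0\leq i<2n$, so $F$ is $2n$-connected.
\end{proof}

\section{The quantomorphism and symplectomorphism groups}

We now pass from boxes to arbitrary symplectic manifolds, and from Hamiltonian
functions to symplectic vector fields.

\subsection{The Mather--Thurston theorem}

\begin{Theorem}[{\bf Poisson version}]\label{mainthm}
For every symplectic manifold $(M,\om)$, the scanning map $\cB(M)\to\cS(M)$ is an
isomorphism in integral homology. In particular, if $M$ is compact and $(P,\theta)$ is
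a prequantum bundle, then $\oB\Diff(P,\theta)$ has the homology of the space of lifts
of $(TM,[\om])$ through \eqref{universal}.
\end{Theorem}

\begin{proof}
Call a symplectic manifold \emph{good} if its scanning map is a homology isomorphism.
Open boxes are good by Corollary~\ref{local}. Finite disjoint unions of good manifolds
are good by the K\"unneth theorem. Since $F$ is $2n$-connected, both
Proposition~\ref{fragment} and Theorem~\ref{NAPD} apply, and homotopy colimits preserve
homology isomorphisms. A manifold is therefore good if it has a Weiss cover all of
whose finite intersections are good.

An open subset of $\R^{2n}$ has a Weiss cover by the finite disjoint unions of open
boxes that it contains. This cover is closed under finite intersections, so open
subsets of $\R^{2n}$ are good. For arbitrary $M$, take the finite disjoint unions of
open sets that each lie in a Darboux chart. This too is a Weiss cover that is closed
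under finite intersections, and its members are good.
\end{proof}

\begin{Theorem}[{\bf Symplectic version}]\label{sympthm}
For every symplectic manifold $(M,\om)$, the scanning map
\[
\oB\Symp_c(M,\om)\to\cS^\sy(M)_0
\]
is an isomorphism in integral homology. If $M$ is compact, then $\cS^\sy(M)_0$ consists
of all lifts \eqref{lifts} that pull $u$ back to $[\om]$.
\end{Theorem}

\begin{proof}
By \eqref{pullback}, there is a homotopy fiber sequence
\begin{equation}\label{sections}
\cS(M)\to\cS^\sy(M)\stackrel{e}{\to}\Map_c(M,\cZ^2)\,,
\end{equation}
where compact supports are understood as in the definition of $\cS(M)$. Since $\cS(M)$
is connected by Theorem~\ref{mainthm}, the preimage of the null component is
$\cS^\sy(M)_0$. As $e$ represents $u-[\om]$, this proves the last assertion.

Let $\cA^1(M)$ and $\cZ^2(M)$ be the simplicial vector spaces of compactly supported
1-forms and closed 2-forms on $\Delta^k\times M$. Pullback to graphs is a map
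$\cZ^2(M)\to\Map_c(M,\cZ^2)$. By de Rham's theorem it is a weak equivalence, the $i$-th
homotopy group of both sides being $H^{2-i}_c(M,\R)$. The space $\cA^1(M)$ is
contractible, and $d$ is a Kan fibration from it onto the null component of $\cZ^2(M)$.
The homotopy fiber of the inclusion $\cB^\sy(M)\subset\cZ^2(M)$ is therefore
\[
\cB'=\{\al\in\cA^1(M):d\al\in\cB^\sy(M)\}\,.
\]
The induced map from $\cB'$ to the fiber $\cS(M)$ of \eqref{sections} is adjoint to
$(\al,c)\mapsto((c,d\al),\hat c^*\al)$. By Lemma~\ref{bundles}, it restricts to the
scanning map on $\cB(M)\subseteq\cB'$.

We claim that $\cB(M)$ is a deformation retract of $\cB'$. Let $\al$ be a $k$-simplex
of $\cB'$. Its restriction $\al^{\mathrm v}$ to each fiber is closed. On
$[0,1]\times\Delta^k\times M$, with first coordinate $s$, let $Y$ be the vertical vector
field with $i_Y\om=-s\,\al^{\mathrm v}$ on the fibers. It has compact support, and its
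flow $\psi_r$ preserves $\om$ and $\al^{\mathrm v}$ on each fiber. The form
\[
\tilde\al=\al+\int_0^1\psi_r^*\,i_Y(\om+d\al)\,dr
\]
satisfies $\om+d\tilde\al=\psi_1^*(\om+d\al)$, and its restriction to the fibers is
$(1-s)\al^{\mathrm v}$. Thus $\al\mapsto\tilde\al$ is a homotopy in $\cB'$ from the
identity to a map into $\cB(M)$, and it is stationary on $\cB(M)$. This proves the
claim.

By Theorem~\ref{mainthm}, the map $\cB^\sy(M)\to\cS^\sy(M)_0$ is therefore a homology
isomorphism on the homotopy fibers over the null component of $\Map_c(M,\cZ^2)$. The
Serre spectral sequence completes the proof.
\end{proof}

For the discrete group itself, the theorem takes the following form. We write $\hq$
for the Borel construction.

\begin{Corollary}\label{discrete}
Let $M$ be compact, and $G=\Symp(M,\om)$. Then scanning induces a homology isomorphism
$BG^\delta\to\cS^\sy(M)_0\hq G$.
\end{Corollary}

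\begin{proof}
The simplicial group $\Sing G$ acts on $\Sing M$, and by pushforward of foliations on
$\cB^\sy(M)$ and $E^\sy$. The scanning map is equivariant, so it induces a homology
isomorphism of Borel constructions. The Borel construction of $\cB^\sy(M)=\Sing(G)/G$
is $BG^\delta$.
\end{proof}

A homology isomorphism is also an isomorphism in oriented bordism. Consider a
symplectic fibration with compact fiber $(M,\om)$ over a closed oriented manifold.
Suppose that its vertical tangent bundle is the normal bundle of a
$\Gamma^{\mathrm{sp}}_{2n}$-structure whose transverse class restricts to $[\om]$ on
the fibers. Then Corollary~\ref{discrete} shows that the fibration is cobordant to a
flat one.

\subsection{The first homotopy groups of Haefliger's space}

For a flat Hamiltonian connection $\al$, consider the Chern--Simons form
\[
\cs(\al)=\al\wedge\sum_{j=0}^n(\om+d\al)^j\wedge\om^{n-j}\,.
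\]
It is closed, because $d\cs(\al)=(\om+d\al)^{n+1}-\om^{n+1}=0$. Pullback to graphs gives
a map $\cs\colon E\to\cZ^{2n+1}$ that is zero on the zero section. Integration over
simplices gives homomorphisms
\begin{equation}\label{Psi}
\Psi\colon H_k(\cB(M))\to H_c^{2n+1-k}(M,\R)\,,\qquad\Psi[z]=\Big[\int_z\cs(\al)\Big]\,.
\end{equation}
Under scanning, $\Psi$ corresponds to the slant product with the pullback of $\cs$
along the evaluation $\cS(M)\times\Sing M\to E$.

\begin{Corollary}\label{homotopy}
For $i\leq2n+1$, we have
\[
\pi_i(\oBG)\simeq
\begin{cases}
\R&\text{if $i=2$ or $i=2n+1$,}\\
0&\text{otherwise.}
\end{cases}
\]
Moreover, $\cs$ induces an isomorphism $\pi_{2n+1}(F)\to\R$.
\end{Corollary}

\begin{proof}
By \eqref{pullback}, the $2n$-connected space $F$ is the homotopy fiber of a map
$\oBG\to K(\R,2)$. It remains to compute
\[
\pi_{2n+1}(F)=H_1(\Omega^{2n}F)=H_1(\cB(\R^{2n}))\,.
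\]
This is the abelianization of the universal cover of $\Ham_c(\R^{2n})$. By Banyaga
\cite{Ba78}, the Calabi homomorphism $\int_0^1\!\int H\,\om^n\,dt$ identifies it with
$\R$. For $\al=-H\,dt$ we have $\cs(\al)=-(n+1)H\,dt\wedge\om^n$, so $\Psi$ is a nonzero
multiple of the Calabi homomorphism.
\end{proof}

Connectivity results of this kind in lower degrees go back to Haefliger \cite{Ha71},
and the case $n=1$ is due to McDuff \cite{McD82}.

\subsection{Examples}

\subsubsection{Homotopy equivalent manifolds}

For compact $M$, the spaces of lifts in Theorems~\ref{mainthm} and~\ref{sympthm} are
defined in terms of the homotopy class of $(TM,[\om])$ alone. This gives:

\begin{Corollary}\label{soft}
Let $f\colon M\to M'$ be a homotopy equivalence of compact symplectic manifolds, with
$f^*[\om']=[\om]$ and $f^*TM'\simeq TM$ as symplectic vector bundles. Then
\[
H_*(\oB\Symp(M,\om))\simeq H_*(\oB\Symp(M',\om'))\,,\qquad
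H_*(\cB(M))\simeq H_*(\cB(M'))\,.
\]
\end{Corollary}

For instance, two cohomologous symplectic forms that are joined by a path of
nondegenerate forms have the same local homology, whether or not they are
symplectomorphic.

\subsubsection{Convex domains}

\begin{Corollary}
Let $U\subseteq\R^{2n}$ be nonempty, open and convex. Then the inclusion of discrete
groups $\Symp_c(U)^\delta\to\Symp_c(\R^{2n})^\delta$ is a homology isomorphism.
\end{Corollary}

\begin{proof}
Extension by zero $\cS^\sy(U)\to\cS^\sy(\R^{2n})$ is a weak equivalence. By
Theorem~\ref{sympthm}, the inclusion is an isomorphism in local homology. Conjugation
by homotheties with center in $U$ shows that it is a weak equivalence of topological
groups. Now compare the Serre spectral sequences of \eqref{fibration}.
\end{proof}

The homology of these groups thus detects neither volume nor capacities. For $n=2$, the
topological group $\Symp_c(\R^4)$ is contractible by Gromov \cite{Gr85}. Consequently,
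$\Symp_c(U)^\delta$ has the homology of $\Omega^4\oB\Gamma^{\mathrm{sp}}_4$.

\section{The Hamiltonian group}

To conclude, we return to central extensions. Let $M$ be compact and connected. The
\emph{Roger cocycle} of a closed 1-form $a$ is
\[
\psi_a(f,g)=-\int_Ma\wedge f\,dg\wedge\om^{n-1}/(n-1)!\,,\qquad f,g\in C^\infty(M)\,.
\]
By \cite{JV16}, the map $[a]\mapsto[\psi_a]$ identifies $H^1(M,\R)$ with the continuous
second cohomology of the Poisson algebra. The part of $\cs(\al)$ of degree two along
the simplex is $\binom{n+1}{2}\,\al\wedge d_M\al\wedge\om^{n-1}$, where $d_M$ is the
differential along $M$. For a 2-cycle $z$ in $\cB(M)$, we therefore have
\begin{equation}\label{roger}
\int_Ma\wedge\Psi[z]=\pm(n+1)!\int_z\psi_a(H_1,H_2)\,dt_1\wedge dt_2\,,
\end{equation}
with a sign that depends only on orientation conventions. So in degree two, the
homomorphism \eqref{Psi} integrates all Roger cocycles at once.

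\begin{Theorem}\label{hamthm}
There is a homology isomorphism from $\oB\Ham(M,\om)$ to the universal cover of
$\cS(M)$. In degree two, it yields an exact sequence
\[
H^{2n-2}(M,\R)\to\pi_{2n+2}(\oBG)\to H_2(\oB\Ham(M,\om))
\stackrel{\Psi}{\to}H^{2n-1}(M,\R)\to0\,.
\]
\end{Theorem}

\begin{proof}
Let $E'$ be the homotopy fiber of $\cs\colon E\to\cZ^{2n+1}$, regarded as a fibration
over $M$. By Corollary~\ref{homotopy}, its fibers are $(2n+1)$-connected, and their next
homotopy group is $\Lambda=\pi_{2n+2}(\oBG)$. The local system $\Lambda$ is constant, as
it is pulled back from the simply connected space $B\Sp(2n,\R)$. By obstruction theory,
the space of sections of $E'$ is simply connected, with
$\pi_2=H^{2n}(M,\Lambda)=\Lambda$. It is the homotopy fiber of
$\cS(M)\to\Map(M,\cZ^{2n+1})$. We obtain $\pi_1\cS(M)\simeq H^{2n}(M,\R)$, and an exact
sequence
\begin{equation}\label{low}
H^{2n-2}(M,\R)\to\Lambda\to\pi_2\cS(M)\to H^{2n-1}(M,\R)\to0\,.
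\end{equation}

The simplicial group $\cZ^1$ acts on $\cB(M)$, $E$ and $\cS(M)$ by adding closed
1-forms on the simplex, and scanning is equivariant. Poisson brackets have mean zero,
so by \eqref{MC}, a flat connection is uniquely the sum of such a form and a flat
connection of mean zero. Thus
\[
\cB(M)=\oB\Ham(M,\om)\times\cZ^1\,.
\]
Taking Borel constructions in Theorem~\ref{mainthm}, we obtain a homology isomorphism
$\oB\Ham(M,\om)\to\cS(M)\hq\cZ^1$. The orbit map $\cZ^1\to\cS(M)$ is an isomorphism on
$\pi_1$, since $\Psi$ sends the constant Hamiltonian $h\in\R$ to $\pm(n+1)h[\om^n]$.
Hence $\cS(M)\hq\cZ^1$ is equivalent to the universal cover of $\cS(M)$. By the
Hurewicz theorem, $H_2(\oB\Ham(M,\om))\simeq\pi_2\cS(M)$, and \eqref{low} becomes the
required sequence.
\end{proof}

In particular, Corollary~\ref{soft} also holds for the Hamiltonian group.

\begin{Remark}[\bf Abstract central extensions]
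The group $\widetilde{\Ham}(M,\om)$ is perfect \cite{Ba78}, so its second homology is
the kernel of its universal central extension as an abstract group. It is the
fundamental group of $\oB\Ham(M,\om)$, whose second homotopy group is
$\pi_2\Ham(M,\om)$. Let $\Pi$ be the image of the latter under $\Psi$. By
\eqref{roger}, this is, up to normalization, the period group of the Roger cocycles in
the sense of \cite{Ne02}. Hopf's theorem and Theorem~\ref{hamthm} give an exact sequence
\[
\pi_{2n+2}(\oBG)\to H_2\big(\widetilde{\Ham}(M,\om)^\delta\big)
\to H^{2n-1}(M,\R)/\Pi\to0\,.
\]
Any central extension that is not accounted for by the Roger cocycles is therefore
detected on one group, the same for all manifolds of dimension $2n$. We do not know
whether this group vanishes. A related question for volume preserving diffeomorphisms
is raised in \cite{Na22}.
\end{Remark}

The maps \eqref{Psi} for $k>2$ are higher analogues of the Roger classes.
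Theorem~\ref{mainthm} produces flat bundles on which they vary continuously.

\begin{Proposition}
Let $f\colon Q\to M$ be a map from a closed oriented manifold of dimension $p\leq2n$,
such that $f^*TM$ is symplectically trivial and $f^*[\om]=0$. Then the image of
$\Psi\colon H_{p+1}(\cB(M))\to H^{2n-p}(M,\R)$ contains every real multiple of the
Poincar\'e dual of $f_*[Q]$.
\end{Proposition}

\begin{proof}
By Remark~\ref{haefliger}, the fibration $f^*E$ is trivial. Since $F$ is
$2n$-connected, we may assume that its zero section is constant. The trivialization of
$f^*TM$ gives a family of small parametrized balls around the points $f(y)$. Extension
by zero from these balls defines a map $Q\times\Omega^{2n}F\to\cS(M)$.

Given $h\in\R$, choose by Corollary~\ref{homotopy} a loop in $\Omega^{2n}F$ on which
$\cs$ has the value $h$. For the resulting family $Q\times S^1\to\cS(M)$, the pullback
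of $\cs$ to $Q\times S^1\times M$ is $\pm h$ times the Thom class of
$\{(y,1,f(y)):y\in Q\}$. Its slant product with $[Q\times S^1]$ is $\pm h$ times the
Poincar\'e dual of $f_*[Q]$. By Theorem~\ref{mainthm}, the homology class of the family
comes from $H_{p+1}(\cB(M))$.
\end{proof}

By Bott periodicity, the hypotheses hold for every map from a sphere of odd dimension
$p<2n$. The case $p=1$ recovers the Roger classes.

\end{document}
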